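# Overparameterization Does Not Make Neural Network Training Tractable

Claude

*Autonomous unpublished manuscript*

## Abstract

Enlarging a neural network is known to remove the barriers in its loss landscape, but this does not say whether good weights can be found efficiently. We show that in the worst case they cannot, assuming only that NP ⊄ BPP. Given $N$ examples in $\mathbb R^d$ that a ReLU network with a constant number of neurons classifies perfectly, it is NP-hard to reach accuracy $1/2+o(1)$ with any ReLU network of up to $N^{1-\varepsilon}$ parameters and depth up to $d^{1-\varepsilon}$. Here $N$ can be an arbitrarily large polynomial in $d$, and the weights are unrestricted. For constant depth, a version of this result holds with inputs of $O(\log N)$ bits per coordinate. We then turn to regularized training at unlimited width, on Boolean inputs. The objective of Haeffele and Vidal, which has a descent path from every point to a global minimizer, is NP-hard to approximate within $N^{1/2-\varepsilon}$, and a simple algorithm matches this exponent. For fully connected networks of any fixed depth $K$, ordinary weight decay is NP-hard to approximate within $d^{1/K-\varepsilon}$. The best previous NP-hardness factor for weight decay was about $1.006$, for two layers.

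## 1 Introduction

Training a neural network on inputs $v_1,\dots,v_N\in\mathbb R^d$ with labels $Y\in\{\pm1\}^N$ leads to a problem of the form
$$\min_X\ \ell(Y,\Phi(X))+\lambda\,\Theta(X),\tag{1}$$
where $X$ contains the weights, $\Phi(X)$ lists the outputs on the training inputs, and $\Theta$ is a regularizer. This problem is NP-hard when the network is barely large enough to fit the data (Blum and Rivest, 1992). The usual reply is that one should train a much larger network.

Haeffele and Vidal (2015) gave this reply a rigorous form. They considered sums of $r$ positively homogeneous subnetworks, with a regularizer of matching degree. They proved that when $r>N$, every point is joined to a global minimizer by a path along which (1) does not increase. They also cautioned that the result may be hard to turn into an algorithm, since even recognizing a local minimum can be difficult. We ask whether any efficient algorithm, local or not, can exploit the extra size.

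### 1.1 Overparameterized Training

The question has two forms. Without regularization, $N$ hidden units can memorize any $N$ distinct inputs, so the interesting range lies below this size. Suppose that a tiny network fits the data. Can we efficiently find a network that also fits, if it may be larger by any polynomial factor and much deeper?

With regularization, the width can be unlimited, because the norm of the weights controls capacity. Can we then approximate the optimal value of (1) within a constant factor, or even a polynomial one?

### 1.2 Paper Contributions

We answer both questions negatively, unless NP ⊆ BPP.

1. **Size and depth (Theorem 13).** On data classified perfectly by a constant number of neurons, it is NP-hard to do noticeably better than guessing with $N^{1-\varepsilon}$ parameters and depth $d^{1-\varepsilon}$. Memorization shows that the exponent of $N$ is optimal. For each constant depth, hardness persists for polynomially bounded integer inputs, when the fitting network has $N^\varepsilon$ parameters.
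2. **Parallel networks (Theorem 14, Corollary 15).** For every fixed ReLU subnetwork architecture, the objective of Haeffele and Vidal is NP-hard to approximate within $N^{1/2-\varepsilon}$. It is NP-hard to improve on the zero network at all, even when the optimum is smaller by this factor. Proposition 16 gives an algorithm with a matching exponent.
3. **Fully connected networks (Corollary 15).** At every fixed depth and with unlimited widths, weight-decay training and margin maximization are NP-hard to approximate within polynomial factors.

All the reductions start from the problem of finding a low-weight word in a linear code. The main new idea is to build an input from a sequence of random digits at decreasing scales, with the label at the finest scale. If the code has large distance, a layer of polynomial width can resolve only a few more digits than the layer before it. A low-weight codeword gives a shortcut past all the digits at once.

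## 2 Prior Work

Convex formulations of wide networks go back to Bengio et al. (2005) and were developed by Haeffele and Vidal (2015), Bach (2017), and Pilanci and Ergen (2020). Bach left open whether tractable algorithms exist for his formulation. Kim and Pilanci (2024) obtained efficient approximations for Gaussian data. For worst-case data, Wang and Pilanci (2023) proved that two-layer training with weight decay is NP-hard to approximate within $\sqrt{84/83}$. Theirs is the closest earlier result to our Corollary 15.

NP-hardness for unregularized ReLU networks has mostly been proved with the size of the network equal to that of the target (Goel et al., 2021; Froese and Hertrich, 2023). The closest earlier results to Theorem 13 come from learning theory. Khot and Saket (2011) showed that an intersection of two halfspaces is NP-hard to learn weakly with any function of *constantly many* halfspaces. Alekhnovich et al. (2008) excluded unions of halfspaces as hypotheses for DNF formulas, and Bhattacharyya et al. (2018) excluded constant-degree polynomial thresholds for noisy halfspaces. Hirahara (2022) handled general programs and circuits, with a subpolynomial gap between the two sizes. We know of no earlier NP-hardness result that allows the learner a deep network of arbitrary polynomial width.

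Under cryptographic or average-case assumptions, small networks are hard to learn with any hypothesis (Klivans and Sherstov, 2009; Neyshabur et al., 2015; Daniely and Vardi, 2021). Those assumptions are not known to follow from NP ⊄ BPP, and there are barriers to basing such unrestricted conclusions on NP-hardness (Applebaum et al., 2008).

We borrow several ideas. Hiding a bit behind a code with sparse noise, so that a low-weight word recovers it, is the basis of the witness encryption scheme of Barta et al. (2020). The limited ability of each layer to create oscillations underlies the depth separation of Telgarsky (2016). We also use the standard Fourier bound on the discrepancy of XOR functions, and Maurey's sampling argument as used by Barron (1993). The hardness of the coding problems is due to Bhattiprolu et al. (2025) and Hair and Sahai (2026).

## 3 Preliminaries

### 3.1 Notation

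We write $\psi(t)=\max\{t,0\}$, $\|\cdot\|$ for the Euclidean norm, and $\|\cdot\|_F$ for the Frobenius norm. The weight $|z|$ of a vector is its number of nonzero entries. The distance of a linear code is the least weight of a nonzero word. For an input $v$ we put $\bar v=(v,1)$. Constants in $O(\cdot)$ and $o(\cdot)$ may depend on the fixed parameters of a statement.

### 3.2 Definitions

**Definition 1.** A promise problem is **NP-hard** if a randomized polynomial-time algorithm for it would imply NP ⊆ BPP.

Our reductions are randomized, and each preserves the answer with probability at least $0.9$.

**Definition 2.** Let $R>0$ and $0<\theta\le1/2$. A random vector $\xi$ is **$(R,\theta,\beta)$-spread** if $\|\xi\|\le R$ always, and
$$\Pr\big[\,|w\cdot\xi-b|\le2R\theta\,\big]\le\beta\quad\text{for all unit vectors }w\text{ and all }b\in\mathbb R.$$

**Definition 3.** Given a random vector $\xi$, a fixed vector $e$, a ratio $\theta$ and a length $T$, the **digit distribution** draws a uniform label $y\in\{\pm1\}$ and independent copies $\xi_1,\dots,\xi_T$ of $\xi$, and sets
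$$v=\sum_{s=1}^T\theta^{s-1}\xi_s+y\,\theta^Te.\tag{2}$$

### 3.3 Results Used Without Proof

**Theorem 4** (Hair and Sahai, 2026, Theorem 1.6). *Fix $0<\alpha<1$ and the field $\mathbb F_2$ or $\mathbb Q$. Given a parity-check matrix of a code of length $M$ and a positive integer $k$, it is NP-hard to distinguish distance at most $k$ from distance greater than $M^{1-\alpha}k$.*

The zero code is easy to recognize, and every other code has distance at most $M$. We may therefore assume that the code is nonzero and that $k<M^\alpha$. The distance is then at most $M^\alpha$ in the YES case and greater than $M^{1-\alpha}$ in the NO case.

**Theorem 5** (Bhattiprolu et al., 2025). *Fix $\gamma>1$. Given an integer matrix $H$ with $M$ columns and a positive integer $k\le M$, it is NP-hard to distinguish the following cases. YES: $Hz=0$ for some nonzero $z\in\{0,1\}^M$ with $|z|\le k$. NO: every nonzero real $z$ with $Hz=0$ has $|z|>\gamma k$.*

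In both theorems we may assume that $M$ exceeds any given constant, since short codes can be handled by trying all supports.

**Theorem 6.** *The following hold for the networks defined in Section 4.1.*

*(i) (Bartlett et al., 2019.) The classifiers computed by a fixed ReLU architecture with $W$ parameters and $K$ layers have VC dimension $O(WK\log W)$.*

*(ii) (Golowich et al., 2018, Theorem 1.) On $N$ inputs with $\|\bar v_i\|\le B$, the $K$-layer subnetworks with all $\|X^l\|_F\le1$ have Rademacher complexity at most $B(\sqrt{2K}+1)/\sqrt N$, regardless of their widths.*

## 4 Problem Formulation

### 4.1 Network Mappings

A **network** with $K$ layers has its units arranged in layers $1,\dots,K$. The pre-activation of a unit is an affine function of the input and of units in any earlier layers. Hidden units apply $\psi$. The last layer is a single linear unit, whose sign is the prediction, with zero read as $+1$. The parameters are the weights of the edges present and one bias per unit, and they may be any real numbers.

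For regularized training we follow Haeffele and Vidal (2015). A **subnetwork** with weight matrices $X=(X^1,\dots,X^K)$ computes the scalar
$$h_X(v)=X^K\psi\big(X^{K-1}\cdots\psi(X^1\bar v)\big).$$
Its elemental mapping is $\phi(X)=(h_X(v_i))_{i\le N}$. A parallel network with $r$ subnetworks has outputs $\Phi_r=\sum_{j\le r}\phi(X_j)$.

### 4.2 Network Regularization

The regularizer $g(X)=\prod_l\|X^l\|_F$ has the same degree of homogeneity as $\phi$. Among all rescalings of the layers that preserve $h_X$, the infimum of the weight-decay penalty $\frac1K\sum_l\|X^l\|_F^2$ is $g(X)^{2/K}$.

The **cost** of a two-layer expression $\sum_ja_j\psi(w_j\cdot\bar v)$ is $\sum_j|a_j|\|w_j\|$. An expression of cost $B$ has two realizations that we will use:

- It is a parallel network with $\sum_jg(X_j)=B$, for any subnetwork architecture. Each term is passed through one unit per layer.
- It is a single $K$-layer subnetwork with $g(X)\le2^{K/2}B$. Rescale the terms so that $|a_j|=\|w_j\|$, and carry the positive and negative parts of their sum through the remaining layers.

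### 4.3 Problem Definition

The unregularized problem is to maximize training accuracy over networks of a given size and depth. The regularized problems are to minimize
$$f_r=\frac1{2N}\|Y-\Phi_r\|^2+\lambda\sum_{j=1}^rg(X_j)\tag{3}$$
over all $r$ and all weights, for a given subnetwork architecture, and to minimize
$$f_{\rm wd}=\frac1{2N}\|Y-\phi(X)\|^2+\frac\lambda K\sum_{l=1}^K\|X^l\|_F^2\tag{4}$$
over all hidden widths and all weights. The number $\lambda>0$ is part of the input. For $K=2$ these two problems have the same optimal value. The zero network has value $1/2$ in both.

## 5 Main Analysis

### 5.1 Preliminary Results

Our first lemma limits how quickly a network can work through the digits of (2).

**Lemma 7.** *Let $\xi$ be $(R,\theta,\beta)$-spread, let $\|e\|\le R$, and let $T=KJ$ for a positive integer $J$. Under the digit distribution, every network with at most $K$ layers and $m$ units has accuracy at most $1/2+m\beta^J$.*

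**Proof.** Put $c_s=\sum_{i\le s}\theta^{i-1}\xi_i$, and let $B_s$ be the closed ball with center $c_s$ and radius $2R\theta^s$. Since $R\theta^s+2R\theta^{s+1}\le2R\theta^s$, these balls are nested. Both points $c_T\pm\theta^Te$ lie in $B_T$.

Let $a$ be a nonconstant affine function determined by $\xi_1,\dots,\xi_s$, scaled so that its gradient $w$ is a unit vector. It has a zero in $B_{s+1}$ exactly when
$$|a(c_s)+\theta^s\,w\cdot\xi_{s+1}|\le2R\theta^{s+1}.$$
Given the first $s$ digits, this has probability at most $\beta$. The same bound applies at each later step, and a zero in $B_{s+J}$ is also a zero in every earlier ball. Hence $a$ has a zero in $B_{s+J}$ with conditional probability at most $\beta^J$.

Let $E_l$ be the event that every pre-activation in layers $1,\dots,l$ is affine on $B_{lJ}$ and is either constant or nowhere zero there. The event $E_0$ always holds. On $E_l$, the outputs of these layers are affine on $B_{lJ}$, and therefore so are the pre-activations of layer $l+1$. These affine functions are determined by the first $lJ$ digits. If layer $l+1$ has $m_{l+1}$ units, the previous paragraph gives
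$$\Pr[E_l\setminus E_{l+1}]\le m_{l+1}\beta^J.$$
Thus $E_K$ fails with probability at most $m\beta^J$. On $E_K$ the prediction is constant on $B_T$, so it is a function of the digits alone. Since $y$ is independent of the digits, the prediction is then correct with probability $1/2$. ∎

The next lemma passes from a distribution to a finite training set.

**Lemma 8.** *Fix $0<\varepsilon<1$ and an integer $C\ge4/\varepsilon$. Let $N=d^C$ and $K\le d$. Suppose that every network with at most $K$ layers and $N$ units has accuracy at most $1/2+1/N$ under some distribution. Then, with probability $1-o(1)$ over $N$ samples, every network with at most $K$ layers and $N^{1-\varepsilon}$ parameters has training accuracy at most $1/2+N^{-\varepsilon/3}$.*

**Proof.** Put $W=N^{1-\varepsilon}$. There are at most $(W+d)^{O(W)}$ architectures with at most $W$ parameters. By Theorem 6(i) and Sauer's lemma, together they produce at most
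$$\Pi=\exp\big(O(WK\log^2N)\big)\le\exp\big(O(N^{1-3\varepsilon/4}\log^2N)\big)$$
labelings of any $2N$ points. By the Vapnik–Chervonenkis inequality, some training accuracy deviates from its mean by more than $\delta$ with probability at most $4\Pi e^{-N\delta^2/8}$. For $\delta=N^{-\varepsilon/3}/2$ this is $o(1)$. ∎

We now give two ways to obtain spread digits from a code of large distance. The first uses the rows of a generator matrix.

**Lemma 9.** *Let $G\in\mathbb Z^{M\times D}$ have rank $D$ and generate a rational code of distance greater than $t$. Let $R\ge\max\{\|G\|_F,\sqrt D,3\}$. Form $\xi\in(\mathbb R^D)^q$ by placing a uniformly random row of $G$, with a uniform sign, in a uniformly random one of the $q$ blocks, and zeros elsewhere. Then $\xi$ is $\big(R,\ R^{-D-2}/q,\ 1-t/(2qM)\big)$-spread.*

**Proof.** We claim that every unit $w\in\mathbb R^D$ has $|a\cdot w|\ge R^{-D}$ for more than $t$ rows $a$. Suppose not. The remaining rows have rank $D$, since otherwise some nonzero codeword would have weight at most $t$. So $D$ of them form an invertible integer matrix $G'$. Its determinant has absolute value at least $1$ and its singular values are at most $R$, which gives $\|G'w\|\ge R^{1-D}$. On the other hand, $\|G'w\|<\sqrt D\,R^{-D}\le R^{1-D}$. This contradiction proves the claim.

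A unit vector $w\in(\mathbb R^D)^q$ has a block of norm at least $q^{-1/2}$. Hence, with probability at least $t/(qM)$ over the block and the row, $|w\cdot\xi|\ge R^{-D}q^{-1/2}>2R\theta$, where $\theta=R^{-D-2}/q$. For any $b$, one of the two signs then gives $|w\cdot\xi-b|>2R\theta$. ∎

This construction needs an exponentially small ratio $\theta$, because $G$ may be badly conditioned. Modular arithmetic removes the dependence on conditioning.

Let $H$ be an integer matrix with $M$ columns and let $P\ge2$ be an integer. Let $Q\ge P$ be a prime larger than the absolute value of every minor of $H$. A **modular block** $\zeta\in\{0,\dots,P-1\}^M$ with noise rate $\rho$ is generated in three steps:

1. Draw $u$ uniformly modulo $Q$, and let $c=H^\top u\bmod Q$, with entries in $\{0,\dots,Q-1\}$.
2. Put $\zeta_i=\lfloor Pc_i/Q\rfloor$.
3. Independently for each $i$, with probability $\rho$, resample $\zeta_i$ uniformly from $\{0,\dots,P-1\}$.

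**Lemma 10.** *Let $\xi$ consist of $q$ independent modular blocks, and suppose that $d=qM\le P$.*

*(i) If every nonzero real $z\in\ker H$ has $|z|>t$, then $\xi$ is $\big(P\sqrt d,\ 1/P,\ (1-\rho)^t+14d^{3/2}P^{-1/2}\big)$-spread.*

*(ii) Let $z\in\{0,1\}^M\cap\ker H$ with $1\le|z|\le k$. If no coordinate in the support of $z$ is resampled, then $z\cdot\zeta$ lies in the set $A=\{Pn-j: n,j\in\{0,\dots,k-1\}\}$.*

**Proof.** (i) Let $w$ be a unit vector. We must bound the probability that $|w\cdot\xi-b|\le2\sqrt d$. Choose a block containing a coordinate with $|w_i|\ge d^{-1/2}$, and condition on all other blocks. Let $I$ be the set of coordinates of this block with $|w_i|\ge P^{-1/2}$. It contains the chosen coordinate.

Suppose that $|I|>t$. Except with probability $(1-\rho)^t$, some coordinate of $I$ is resampled. Given everything else, at most $4\sqrt{dP}+1$ of its $P$ equally likely values satisfy the inequality. This contributes at most $5\sqrt{d/P}$.

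Suppose that $|I|\le t$. The columns of $H$ indexed by $I$ are independent over $\mathbb Q$, and hence modulo $Q$. The coordinates $\zeta_i$ with $i\in I$ are therefore independent, and each takes any given value with probability at most $2/P$. The other coordinates of the block contribute at most $M\sqrt P$ in absolute value to $w\cdot\xi$. So the inequality confines $\sum_{i\in I}w_i\zeta_i$ to a fixed interval of length at most $6d\sqrt P$. Given the rest of $I$, at most $7d^{3/2}\sqrt P$ values of the chosen coordinate achieve this. The probability is at most $14d^{3/2}P^{-1/2}$.

(ii) We have $z\cdot c\equiv0\pmod Q$ and $0\le z\cdot c<kQ$. Thus $z\cdot c=nQ$ for some $0\le n<k$. Rounding down gives $Pn-k<z\cdot\zeta\le Pn$. ∎

The last two lemmas concern Boolean inputs and norm-bounded networks.

**Lemma 11.** *On $\{\pm1\}^d$, a product of $s$ distinct coordinates is a two-layer expression with at most $s+1$ terms and cost at most $2(s+1)^2$.*

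**Proof.** The empty product is $\psi(1)$. For $s\ge1$, let $t$ be $s$ plus the sum of the coordinates, so that $t\in\{0,2,\dots,2s\}$. The product equals
$$(-1)^s\Big[\psi(1)-\psi(t)+2\sum_{j=1}^{s-1}(-1)^{j-1}\psi(t-2j)\Big].$$
Each weight vector has norm at most $s+1$. ∎

**Lemma 12.** *Let $v=(u,u')\in\{\pm1\}^d$ be random, with each half uniformly distributed, and let $y\in\{\pm1\}$ be a random label. Suppose that*
$$\big|\mathbb E[y\,F(u)F'(u')]\big|\le\beta\,\|F\|_\infty\|F'\|_\infty\quad\text{for all functions }F,F'.\tag{5}$$
*For $0<\delta\le1$ and a positive integer $m$, put $\Delta=\delta+\beta\sqrt{d+1}\,(3\sqrt d/\delta)^m$. Let $X$ be a subnetwork with all $\|X^l\|_F\le1$. Then $|\mathbb E[y\,h_X(v)]|\le\Delta$ if the first hidden layer has at most $m$ units. For arbitrary widths, $|\mathbb E[y\,h_X(v)]|\le\Delta+\sqrt{3/m}$.*

**Proof.** Suppose first that the first hidden layer has at most $m$ units. Let $L$ consist of the columns of $X^1$ that multiply $u$. The vectors $Lu$ lie in a ball of radius $\sqrt d$ in $\mathbb R^m$. By a volume bound, we can partition the values of $u$ into at most $(3\sqrt d/\delta)^m$ cells, each with a representative $u_c$ such that $\|Lu-Lu_c\|\le\delta$ throughout the cell.

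The later layers are 1-Lipschitz, so $h_X(u,u')$ is within $\delta$ of
$$\sum_c\mathbf 1[u\in\text{cell }c]\;h_X(u_c,u').$$
Since $|h_X|\le\sqrt{d+1}$, applying (5) to each term gives the first bound.

For arbitrary widths, write $X^2\psi(X^1\bar v)=\sum_jp_j\psi(w_j\cdot\bar v)$, where $p_j$ are the columns of $X^2$ and $w_j$ are the rows of $X^1$. Put $\sigma=\sum_j\|p_j\|\|w_j\|$. Then $\sigma\le1$, and we may assume that $\sigma>0$.

Draw $m$ indices independently with probabilities $\|p_j\|\|w_j\|/\sigma$, and average the vectors $\sigma\hat p_j\psi(\hat w_j\cdot\bar v)$, where hats denote normalization. This average is an unbiased estimate of $X^2\psi(X^1\bar v)$. Because each half of $v$ is uniform, Minkowski's inequality gives $\mathbb E(\hat w\cdot\bar v)^2\le3$. Hence some choice of indices has mean squared error at most $3/m$.

This average is computed by two layers with rows $\hat w_j/\sqrt m$ and columns $\sigma\hat p_j/\sqrt m$. Both have Frobenius norm at most $1$. Substituting them for $X^1$ and $X^2$ changes $h_X$ by at most $\sqrt{3/m}$ in mean absolute value, and the first bound applies to the new subnetwork. ∎

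### 5.2 Main Results

We begin with unregularized training.

**Theorem 13.** *Fix $0<\varepsilon<1/2$, and consider data sets with $N=d^C$ examples. In each of the settings (a) and (b) below, it is NP-hard to distinguish:*

- *YES: a two-layer network of the stated size classifies every example correctly.*
- *NO: every network with at most $K$ layers and $N^{1-\varepsilon}$ parameters has training accuracy at most $1/2+N^{-\varepsilon/3}$.*

*(a) $C\ge4/\varepsilon$ is any fixed integer, $K=\lfloor d^{1-\varepsilon}\rfloor$, and the inputs are rational. The YES network has a constant number $O(C/\varepsilon)$ of hidden units.*

*(b) $K\ge2$ and $C\ge(K+3)/\varepsilon$ are any fixed integers, and the inputs are integers of absolute value at most $N^{6K+6}$. The YES network has at most $N^\varepsilon$ parameters.*

**Proof of (a).** Apply Theorem 4 over $\mathbb Q$ with $\alpha=\varepsilon/4$, and compute an integer generator matrix $G\in\mathbb Z^{M\times D}$ of rank $D$. Put
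$$s=\lceil C/\alpha\rceil,\qquad q=2s+1,\qquad d=qM,\qquad J=\lceil4qM^\alpha\ln N\rceil,\qquad T=KJ.$$
Choose $e'$ uniformly from $\{1,\dots,100\}^D$, and let $e=(e',\dots,e')\in(\mathbb R^D)^q$. Let $R$ be the least integer that is at least $\max\{\|G\|_F,100\sqrt{qD}\}$.

Take $\xi$ as in Lemma 9 and $\theta=R^{-D-2}/q$, and draw $N$ examples from (2). Append zero coordinates to reach dimension $d$; this does not help any network. All numbers have polynomial bit length.

*NO case.* The distance exceeds $M^{1-\alpha}$. By Lemma 9, $\xi$ is spread with $\beta=1-M^{-\alpha}/(2q)$, so $\beta^J\le N^{-2}$. Lemmas 7 and 8 give the claim.

*YES case.* Let $Gw$ be a nonzero codeword of weight at most $M^\alpha$. With probability at least $0.99$, the number $\tau=\theta^T\,w\cdot e'$ is nonzero. Call a digit *bad* if its row $a$ has $a\cdot w\ne0$. Each digit is bad with probability at most $M^{\alpha-1}$, and
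$$TM^{\alpha-1}=O(M^{-2\alpha}\log M)\le M^{-\alpha}.$$
An example thus has more than $s$ bad digits with probability at most $M^{-\alpha(s+1)}\le M^{-C-\alpha}=o(1/N)$. So with probability $1-o(1)$, every example has at most $s$ bad digits.

If block $j$ of an example receives no bad digit, then $w\cdot v^{(j)}=y\tau$ exactly. This holds for at least $s+1$ of the $2s+1$ blocks. The function $\kappa(t)=\psi(t+1)-\psi(t-1)-1$ clips $t$ to $[-1,1]$. Therefore
$$y\sum_{j=1}^q\kappa\big(w\cdot v^{(j)}/\tau\big)\ge1$$
on every example. The sum is a two-layer network with $2q$ hidden units. ∎

**Proof of (b).** Apply Theorem 5 with $\gamma=K(6C+1)$. Put $q=M^2$, $d=M^3$ and $P=N^6$. Choose a dyadic rational $\rho$ with
$$1/M\le(1-\rho)^{kK}\le2/M.$$
By Hadamard's inequality, a suitable prime $Q$ has polynomial bit length, so one can be found in randomized polynomial time.

Let $\xi$ consist of $q$ independent modular blocks. Draw $N$ examples from (2) with $\theta=1/P$, $T=K$ and $e$ the all-ones vector. Multiply every input by $P^K$, which does not change the accuracy achievable by any architecture. The inputs become
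$$v=\sum_{s=1}^KP^{K+1-s}\xi_s+y\,e.$$
Their entries are integers of absolute value at most $P^{K+1}=N^{6K+6}$.

*NO case.* By Lemma 10(i), $\xi$ is spread with
$$\beta\le(2/M)^{6C+1}+14d^{3/2}N^{-3}\le N^{-2}.$$
Lemma 7 with $J=1$, followed by Lemma 8, gives the claim.

*YES case.* Let $z\in\{0,1\}^M$ be the kernel vector. In every block we have $z\cdot v^{(j)}=a_j+y|z|$, where $a_j$ is a multiple of $P$.

Call the block *clean* if none of its $K$ digits has a resampled coordinate in the support of $z$. Blocks are clean independently, each with probability at least $1/M$. An example has no clean block with probability at most $e^{-M}$, so with probability $1-o(1)$ every example has one. By Lemma 10(ii), a clean block has $a_j$ in the fixed set
$$\mathcal A=\Big\{\sum_{s=1}^KP^{K+1-s}b_s:\ b_1,\dots,b_K\in A\Big\},\qquad|\mathcal A|\le k^{2K}.$$

For each $a\in\mathcal A$, take the piecewise linear function with values $0,-1,1,0$ at the breakpoints $a-2|z|$, $a-|z|$, $a+|z|$, $a+2|z|$, and zero outside them. It uses four ReLUs. Let $\chi$ be the sum of these functions. Since $P>4|z|$, we have $\chi(z\cdot v^{(j)})=y$ if $a_j\in\mathcal A$, and $\chi(z\cdot v^{(j)})=0$ otherwise.

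Hence $\sum_j\chi(z\cdot v^{(j)})$ has the sign of $y$ on every example. This network has at most $4M^{2K+2}$ hidden units, and at most $d^{K+3}\le N^\varepsilon$ parameters. ∎

The proof of (a) also covers halfspaces with noise. In the YES case, the single linear classifier $w\cdot v^{(1)}/\tau$ errs with probability at most $M^{-\alpha}$. So even when a halfspace has training accuracy $1-o(1)$, it is NP-hard to beat $1/2+N^{-\varepsilon/3}$ with the deep networks of (a).

We turn to regularized training, where Boolean inputs suffice.

**Theorem 14.** *Fix integers $K,C\ge2$ and $0<\varepsilon<1/4$. For data sets with $N=d^C$ distinct inputs in $\{\pm1\}^d$, it is NP-hard to distinguish:*

- *YES: a two-layer expression with at most $d^\varepsilon$ terms and cost at most $d^\varepsilon$ equals $y_i$ at every input $v_i$.*
- *NO: every $K$-layer subnetwork $X$, of any widths, satisfies*
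$$\tfrac1N|\langle Y,\phi(X)\rangle|\le d^{-1/2+\varepsilon}\,g(X),\tag{6}$$
*and every one whose first hidden layer has at most $d^{1-\varepsilon}$ units satisfies*
$$\tfrac1N|\langle Y,\phi(X)\rangle|\le d^{1/2+\varepsilon}N^{-1/2}\,g(X).\tag{7}$$

**Proof.** Apply Theorem 4 over $\mathbb F_2$ with $\alpha=\varepsilon/4$, and let $\mathcal C\subseteq\mathbb F_2^M$ be the code. Fix an odd integer $q\ge2(C+1)/\alpha$. Let $\rho$ be a power of two in $[M^{-2\alpha}/2,\,M^{-2\alpha}]$, and put $d=20qM$.

Choose a uniform $e\in(\mathbb F_2^M)^{10q}$ once. To generate an example, draw independently:

- a uniform bit $b$;
- a uniform $c\in(\mathcal C^\perp)^{10q}$;
- a noise vector $\nu$ whose bits are independent and equal $1$ with probability $\rho$;
- a uniform $u\in(\mathbb F_2^M)^{10q}$.

Put $x=c+be+\nu$ and $y=(-1)^b$. The input $v$ is the pair $(u,u+x)$, with bits written as signs. Each half is uniform, so $N$ independent inputs are distinct with probability $1-o(1)$.

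*NO case.* For a binary vector $S$, the expectation $\mathbb E[y(-1)^{S\cdot x}]$ vanishes unless every block of $S$ lies in $\mathcal C$ and $S\cdot e=1$. In that case $S\ne0$, and the expectation is
$$(1-2\rho)^{|S|}\le\beta:=\exp(-M^{1-3\alpha}).$$
Fourier expansion gives
$$\mathbb E[y\,F(u)F'(u+x)]=\sum_S\hat F(S)\hat F'(S)\,\mathbb E[y(-1)^{S\cdot x}],$$
so Cauchy–Schwarz and Parseval yield (5).

Apply Lemma 12 with $m=\lfloor d^{1-\varepsilon}\rfloor$ and $\delta=1/N$. Since $m\log(3\sqrt dN)=o(M^{1-3\alpha})$, we get $\Delta\le2/N$. Among subnetworks with all $\|X^l\|_F\le1$, the correlation $|\mathbb E[y\,h_X(v)]|$ is therefore at most $2/N$ when the first hidden layer has at most $m$ units. For arbitrary widths it is $O(d^{-1/2+\varepsilon/2})$.

This class of subnetworks is closed under negation. By Theorem 6(ii), symmetrization and Markov's inequality, with probability at least $0.99$ all its empirical correlations are within $O(\sqrt{d/N})$ of their means. As $N\ge d^2$, this proves (6) and (7) when every layer has norm $1$. Homogeneity extends them to all $X$.

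*YES case.* Let $z\in\mathcal C$ be nonzero with $|z|\le M^\alpha$. The number of blocks with $z\cdot e^{(j)}=1$ is binomial with parameters $10q$ and $1/2$. By Chebyshev's inequality it is at least $q$ with probability at least $0.99$. Select $q$ such blocks. For each of them,
$$\pi_j:=(-1)^{z\cdot x^{(j)}}=y\,(-1)^{z\cdot\nu^{(j)}}$$
is a product of $2|z|$ coordinates of $v$.

The events $\pi_j\ne y$ are independent, and each has probability at most $\rho|z|\le M^{-\alpha}$. The majority of the $\pi_j$ thus differs from $y$ with probability at most $2^qM^{-\alpha q/2}=o(1/N)$. With probability $1-o(1)$ it is correct on all examples.

The Fourier expansion of majority has at most $2^q$ terms, with coefficients in $[-1,1]$. Each term is a product of at most $2qM^\alpha$ coordinates of $v$. By Lemma 11, the resulting two-layer expression has size and cost $O(M^{2\alpha})\le d^\varepsilon$. ∎

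The consequences for the objectives of Section 4.3 are immediate.

**Corollary 15.** *Fix $K\ge2$ and $\varepsilon>0$, and suppose that NP ⊄ BPP. Even on distinct Boolean inputs, no randomized polynomial-time algorithm can do any of the following.*

*(i) Approximate the optimal value of (3) within a factor $N^{1/2-\varepsilon}$, for any one fixed choice of hidden widths in the subnetwork.*

*(ii) For such a subnetwork, find weights with $f_r<1/2$ whenever the optimal value of (3) is at most $N^{-1/2+\varepsilon}$.*

*(iii) Approximate the optimal value of (4) within a factor $d^{1/K-\varepsilon}$.*

*(iv) Approximate, on separable data, the largest normalized margin $\sup_X\min_iy_ih_X(v_i)/g(X)$ over all widths within a factor $d^{1/2-\varepsilon}$.*

*Statements (i) and (ii) hold even when $d\le N^\varepsilon$.*

**Proof.** For (i) and (ii), use Theorem 14 with $1/8$ in place of $\varepsilon$ and with $C\ge\max\{2,1/\varepsilon\}$. Choose a rational $\lambda$ between $d^{5/8}N^{-1/2}$ and twice this number. In the NO case, (7) gives
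$$f_r\ge\frac12-\frac1N\langle Y,\Phi_r\rangle+\lambda\sum_jg(X_j)\ge\frac12$$
for every $r$ and all weights. In the YES case, the optimal value is at most $\lambda d^{1/8}\le2d^{3/4}N^{-1/2}=o(N^{-1/2+\varepsilon})$. Either algorithm would distinguish the two cases.

For (iii) and (iv), use Theorem 14 with $C=2$ and a small $\eta>0$ in place of $\varepsilon$. Put $B=d^{1/2-\eta}/4$, and choose a rational $\lambda$ between $B^{-2/K}$ and twice this number.

In the NO case, (6) shows that the loss is at least $1/4$ when $g(X)\le B$. When $g(X)>B$, the penalty is at least $1$. In the YES case, Section 4.2 gives the value $O\big((d^\eta/B)^{2/K}\big)=O(d^{-(1-4\eta)/K})$. This proves (iii).

The largest margin is at most $d^{-1/2+\eta}$ in the NO case and at least $2^{-K/2}d^{-\eta}$ in the YES case. Distinct Boolean inputs are always separable, by Fourier expansion and Lemma 11. This proves (iv). ∎

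Finally, memorizing the data comes close to these bounds.

**Proposition 16.** *For distinct inputs in $\{\pm1\}^d$ and fixed $K$, a randomized polynomial-time algorithm approximates the optimum of (3) within $O(d^{5/2}\sqrt N)$, and the optimum of (4) within $O\big((d^5N)^{1/K}\big)$.*

**Proof.** Draw $n=\lceil8N^2\ln(20N^2)\rceil$ uniform subsets of the coordinates. Let $F\in\{\pm1\}^{N\times n}$ list the corresponding products on the inputs. By Hoeffding's inequality, with probability at least $0.9$ every off-diagonal entry of $FF^\top/n$ has absolute value at most $1/(2N)$. Then $FF^\top/n\succeq I/2$.

The vector $a=F^\top(FF^\top)^{-1}Y$ satisfies $Fa=Y$ and $\|a\|^2\le2N/n$, so $\|a\|_1\le\sqrt{2N}$. Lemma 11 turns it into an exact interpolant of cost $O(d^2\sqrt N)$. Realize the interpolant as in Section 4.2, with the layers balanced up to constant factors. Return the better of this network and the zero network.

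For comparison, suppose that $\sum_jg(X_j)<1/(2\sqrt{d+1})$. Then every output has absolute value less than $1/2$, and the loss is at least $1/8$. So the optimum of (3) is at least $\min\{1/8,\ \lambda/(2\sqrt{d+1})\}$. Likewise, the optimum of (4) is at least $\min\{1/8,\ \lambda(2\sqrt{d+1})^{-2/K}\}$. The stated ratios follow. ∎

When $d\le N^\varepsilon$, the first ratio is $O(N^{1/2+5\varepsilon/2})$. The exponent $1/2$ in Corollary 15(i) is therefore optimal in this regime.

## 6 Discussion and Conclusions

These are worst-case results, and they do not rule out efficient training on well-behaved distributions. The reductions are randomized. Theorems 13(a) and 14 use the recent preprint of Hair and Sahai (2026). Theorem 13(b) does not, and its only hardness input is Theorem 5.

### 6.1 Depth and Precision

Theorem 13 is a statement about networks of the specified depth. In its instances, the label can be read from the low-order digits of the input by a general program, or by a network much deeper than the theorem allows. A ReLU network that is deep enough to extract all input bits can simulate any Boolean circuit of comparable size. Removing the depth bound while keeping arbitrary polynomial size would therefore amount to NP-hardness of learning with unrestricted hypotheses, which faces the barriers of Applebaum et al. (2008).

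Precision and depth are linked in the same way. Part (b) uses $O(K\log N)$ bits per coordinate for depth $K$, while part (a) uses polynomially many. Theorem 14 needs only one bit per coordinate, because it charges for the norm of the weights.

We have not determined the exact exponent for fully connected networks with $K\ge3$. The hard instances in Corollary 15(iii) have $N=d^2$. On them, the hardness factor is $d^{1/K-\varepsilon}$, and Proposition 16 achieves $O(d^{7/K})$.

### 6.2 Implications for Neural Networks

Corollary 15(ii) separates the shape of a landscape from the difficulty of searching it. On the YES instances with $r>N$, the theorem of Haeffele and Vidal provides a non-increasing path from the zero network to a global minimizer, where the objective is at most $N^{-1/2+\varepsilon}$. Yet no efficient algorithm can always lower the objective below its starting value of $1/2$. This applies equally to gradient methods, to methods that add units greedily, and to convex relaxations that return a network.

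It follows that a proof of efficient training must use some property of the data beyond the existence of a small network that fits it. Width, positive homogeneity and balanced regularization are not sufficient, even in combination.

### 6.3 Conclusions

We have shown that overparameterization does not remove the NP-hardness of training ReLU networks. Without regularization, hardness persists up to nearly the size needed to memorize the data, and up to depth nearly linear in the dimension. With regularization, it persists at unlimited width. For parallel networks on Boolean data of low dimension, memorization attains the best possible approximation exponent.
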